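\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{qs}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\WW}{\mathbb W}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\XB}{\check X}
\newcommand{\FIPS}{\mathbf{FIPS}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
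\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\sHom}{\mathcal H\!om}
\newcommand{\dSS}{\dot{\mathrm{SS}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Auteq}{Auteq}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\colim}{colim}
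\DeclareMathOperator{\Mir}{Mir}

\title{\textbf{Mirror stops and the toric monodromy conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The fundamental group of the complement of the GKZ discriminant is conjectured to act on the derived category of a toric Calabi--Yau variety, with loops at large radius acting by line bundles and wall crossings acting by window equivalences. We prove this conjecture in every dimension and over every field, and we extend it to all semiprojective toric stacks with nef anticanonical class.

To do so, we write a nondegenerate Laurent polynomial in moment coordinates and obtain from it a stop in the cotangent bundle of a torus. The categories of sheaves microsupported in these stops form a local system over the whole parameter space, and we compute its parallel transport across every wall.
\end{abstract}

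\section{Introduction}

Homological mirror symmetry matches the derived category of a toric variety $\XB$ with a Fukaya category of a Laurent polynomial $\sum_{a\in A}c_az^a$, whose exponents generate the rays of the fan. The coefficients $c_a$ do not appear on the $B$-side. On the $A$-side they can be moved around loops, and this should produce autoequivalences of $D^b(\XB)$. The braid group actions of Seidel and Thomas \cite{ST} are the basic example.

Suppose that $\XB$ is Calabi--Yau. The coefficients should then range over the Fayet--Iliopoulos parameter space
\[
\FIPS=\bigl[(\CC^A\setminus V(E_A))/T_\CC\bigr],
\]
where $E_A$ is the principal $A$-determinant and the torus $T_\CC$ rescales the variables $z$. The variety $\XB$ is one of several phases of a toric GIT problem, and each phase has a large radius region in $\FIPS$. We take the following prediction from Barbieri, Hanlon and Hicks \cite[Conjecture 1.2 and \S2.2.2]{BHH}; see also \cite{HHP,DS,Kite}.

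\begin{conj}[Toric monodromy conjecture]\label{conj:main}
There is an action $\pi_1(\FIPS)\to\Auteq(D^b(\XB))$. More precisely, the fundamental groupoid of $\FIPS$ acts on the derived categories of the phases. Loops in a large radius region act by line bundles, and paths crossing the wall between two phases act by window equivalences.
\end{conj}

The line bundles and windows are what give the conjecture its content, since they exclude the trivial action. The difficulty is that $\pi_1(\FIPS)$ has no known useful presentation in general, so its relations cannot be checked one by one. In \cite{BHH} the action is constructed for the $A_{n-1}$ surface singularities by moving the Legendrian stop mirror to $\XB$ through a space of graphs. In this paper we attach a stop to every point of $\FIPS$, in any dimension, and use these stops to prove Conjecture \ref{conj:main}.

\subsection{Results}

Fix a field $\Bbbk$, a lattice $N$ with dual $M$, and a finite set $A\subset N$ spanning $N_\RR$. Our only hypothesis is the following.
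\begin{equation}\label{eq:nef}
\text{Every element of $A$ lies on a face of $\conv(A\cup\{0\})$ that does not contain $0$.}
\end{equation}
It holds in the Calabi--Yau case, where $A$ lies in an affine hyperplane missing the origin. It also holds for the ray generators of any semiprojective toric stack with nef anticanonical class. In this generality $\FIPS$ parameterizes the polynomials that are nondegenerate at infinity (Section \ref{sec:phases}).

Let $T=M_\RR/M$ and $C=\cone(A)$. The weighted moment map $z\mapsto(\arg z,\sum|c_az^a|\,a)$, applied face by face, turns $\sum c_az^a$ into a function $W_c$ on $T\times C\subset T^*T$ that is homogeneous of degree one. We take as our stop the cone over a fiber, and set
\[
\Lambda_c=W_c^{-1}(\RR_{>0}),\qquad \cC_c=\{\cF\in\Sh(T)\mid \MS(\cF)\subset\Lambda_c\cup\text{zero section}\}.
\]

\begin{mainthm}\label{thm:A}
The categories $\cC_c$ are the fibers of a local system of $\Bbbk$-linear presentable stable $\infty$-categories on $\FIPS$.
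\end{mainthm}

The next two theorems identify this local system on the $B$-side. Write $c_a=e^{-\lambda_a+2\pi i\gamma_a}$, and let $D_a$ be the toric divisor attached to $a\in A$.

\begin{mainthm}\label{thm:B}
Let $\XB_\Sigma$ be a phase. Over the universal cover of its large radius region, the local system is identified with the constant one with fiber $\QCoh(\XB_\Sigma)$. The loop that increases $\gamma_a$ by one acts by $-\otimes\cO(-D_a)$.
\end{mainthm}

\begin{mainthm}\label{thm:C}
Let $\XB_-$ and $\XB_+$ be phases separated by a wall with primitive relation $l\in\ZZ^A$, and put $\eta=\sum_{l_a>0}l_a$. Suppose that $y=\la l,\gamma\ra$ is not in $\eta/2+\ZZ$. Then parallel transport across the wall with $\gamma$ fixed, along the path of Lemma \ref{lem:wall}, is the window equivalence $\QCoh(\XB_-)\to\QCoh(\XB_+)$ defined by the line bundles $\cO(D)$ with
\[
|\la l,D\ra-y|<\eta/2 .
\]
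\end{mainthm}

This inequality is the grade restriction rule of Herbst, Hori and Page \cite{HHP}. Passing to compact objects in the three theorems gives the following.

\begin{maincor}\label{cor:D}
Conjecture \ref{conj:main} holds for every toric Calabi--Yau GIT problem as above. It holds more generally for every semiprojective toric stack with nef anticanonical class. In particular, line bundle twists and window equivalences satisfy every relation that holds between the corresponding paths in $\FIPS$.
\end{maincor}

The nef hypothesis cannot be dropped (Remark \ref{rem:sharp}).

The proof rests on the inequality $\{\Re W_c,\Im W_c\}\ge\kappa|\xi|$ for the Poisson bracket, where $\xi$ is the cotangent coordinate and $\kappa>0$. This inequality expresses the nondegeneracy of $c$, and it is the main input to Theorem \ref{thm:A}. The function $W_c$ is in general only Lipschitz, but its Lipschitz constant is independent of $c$. The tropical limit therefore satisfies the same hypotheses as $W_c$ and is joined to it by a straight line. As a result we need neither to tailor a hypersurface nor to compute a skeleton.

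\subsection{Related results}

The following cases of Conjecture \ref{conj:main}, and the following ingredients of our proof, were known.
\begin{itemize}
\item Halpern-Leistner and Sam \cite{HLSam} proved the conjecture for quasi-symmetric GIT problems, where the discriminant is a hyperplane arrangement in logarithmic coordinates. Donovan and Segal \cite{DS} treated deformations of $A_n$ singularities. Kite \cite{Kite} studied large radius paths and two-dimensional parameter spaces, and Barbieri's thesis (see \cite[\S2.2.2]{BHH}) studies threefolds of Picard rank two.
\item \v Spenko and Van den Bergh \cite{SVdB} constructed an action on the derived category of the toric boundary $\partial\XB$, using the wrapped Fukaya category of a fiber and \cite{GS}. They leave the action on $D^b(\XB)$ open.
\item Line bundle monodromy is due to Hanlon \cite{Han}. The mirror equivalence at the tropical limit is the coherent-constructible correspondence \cite{FLTZ,Kuw}, which we use in the form given by Shende \cite{She}. Families of skeleta realizing window equivalences appear in \cite{ZhoVGIT,HZ}.
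\item Zhou \cite{Zho} proved that sheaf categories are invariant under isotopies of Weinstein hypersurfaces; see also \cite{NS}. Section \ref{sec:local} follows his strategy. A small positive push controls morphisms, and the limit of a contracting flow extends objects. We give a full proof because our stops are Lipschitz and come with no stratified skeleton.
\end{itemize}

\subsection{Questions}

Theorem \ref{thm:C} computes the loop that encloses all branches of the discriminant near a wall. It does not separate these branches. We also make no claim that the action is faithful, or that it is determined by Theorems \ref{thm:B} and \ref{thm:C}.

\begin{qs}
Does the meridian of each component of $V(E_A)$ act by the spherical twist predicted in \cite{KiS}?
\end{qs}

Our potentials, and Appendix \ref{app}, make sense for triangulations that are not regular. A positive answer to the next question would therefore extend derived equivalence to nonprojective toric crepant resolutions.

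\begin{qs}
Can the tropical potentials of any two triangulations of $A$ be joined by an admissible family in the sense of Definition \ref{df:pot}?
\end{qs}

\subsection{Outline}

Section \ref{sec:review} recalls what we need from toric GIT and microlocal sheaf theory. Section \ref{sec:stops} constructs the stops. Section \ref{sec:local} proves an invariance theorem and deduces Theorem \ref{thm:A}. Section \ref{sec:appl} proves Theorems \ref{thm:B} and \ref{thm:C} and gives examples. Appendix \ref{app} contains the mirror equivalence at the tropical limit.

\section{A review of toric phases and microlocal sheaves}\label{sec:review}

All categories are $\Bbbk$-linear stable $\infty$-categories unless stated otherwise, and all functors are derived. We write $\ee(s)=e^{2\pi is}$ and $d=|A|$, and we fix a Euclidean norm on $N_\RR$.

\subsection{Phases and the parameter space}\label{sec:phases}

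For $m\in\CC^A$ put $Am=\sum m_aa$. The dual map embeds $M$ in $\ZZ^A$ and $M_\RR$ in $\RR^A$.

An \emph{outer face} is a nonempty face $F$ of $\conv(A\cup\{0\})$ that misses the origin. We write $N_F$ for its linear span, and sums over $a\in F$ run over $A\cap F$. The cones over the outer faces cover $C$. Let $h\colon C\to\RR_{\ge0}$ be the function that is linear on each of these cones and equals $1$ on the outer faces. By \eqref{eq:nef}, $h(a)=1$ for all $a\in A$. For $m\ge0$ we have $\sum m_a\ge h(Am)$, with equality exactly when $m$ is supported on an outer face.

The torus $T_\CC=\Hom(N,\CC^*)$ acts on $\CC^A$ by $(z\cdot c)_a=z^ac_a$. Define
\[
\cU=\Bigl\{c\in\CC^A\ \Big|\ \sum_{a\in F}c_az^a\,a\neq0\text{ for all outer faces $F$ and all }z\in T_\CC\Bigr\},\qquad \FIPS=[\cU/T_\CC].
\]
In the Calabi--Yau case $\cU=\CC^A\setminus V(E_A)$; see \cite[Chapter 10]{GKZ} and \cite[\S2.1]{SVdB}. In general $\cU$ contains $\CC^A\setminus V(E_A)$, so our local system also restricts to that smaller space.

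Let $\Sigma$ be a simplicial fan with support $C$ whose rays are generated by elements of $A$. We identify each cone with its set of generators. For $\xi\in C$, let $m^\Sigma(\xi)$ be the unique vector $m\ge0$ that is supported on a cone of $\Sigma$ and has $Am=\xi$. Put
\[
\cA_\Sigma=\{\lambda\in\RR^A\mid \la\lambda,m\ra>\la\lambda,m^\Sigma(Am)\ra\text{ for all $m\ge0$ with }m\ne m^\Sigma(Am)\}.
\]
We call $\Sigma$ a \emph{phase} if $\cA_\Sigma$ is nonempty and every cone of $\Sigma$ lies in the cone over an outer face. The open convex cone $\cA_\Sigma$ is then the preimage of a chamber of the secondary fan \cite[Chapter 14]{CLS}. Its closure contains $(1,\dots,1)$.

Let $S=\Bbbk[x_a\mid a\in A]$, graded by $\ZZ^A/M$, and let $G$ be the diagonalizable group with this character group. The toric stack of $\Sigma$ is
\[
\XB_\Sigma=[U_\Sigma/G],\qquad U_\Sigma=\{x\in\Aff^A\mid\{a\mid x_a=0\}\in\Sigma\}.
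\]
Each $D\in\ZZ^A$ gives a line bundle $\cO(D)$, and $D_a$ is the $a$-th basis vector. The compact objects of $\QCoh(\XB_\Sigma)$ form $D^b(\XB_\Sigma)$. The two conditions on a phase say that $\XB_\Sigma$ is semiprojective and that $\sum D_a$ is nef. Here and throughout, toric stacks are smooth with trivial generic stabilizer. In the Calabi--Yau case every chamber is a phase.

\subsection{Window equivalences}\label{sec:windows}

Suppose that the chambers of two phases $\Sigma_\pm$ share a wall. The wall spans a hyperplane $l^\perp$, where $l\in\ZZ^A$ is primitive, $Al=0$, and $l>0$ on $\cA_{\Sigma_+}$. Both closed chambers contain $(1,\dots,1)$, so $\sum l_a=0$. Put $\eta=\sum_{l_a>0}l_a$.

Choose a rational point $\lambda_0$ in the relative interior of the wall that is generic in the following sense. If a subspace $M_\RR+\RR^{A\setminus J}$ with $J\subset A$ contains $\lambda_0$, then it contains $l^\perp$. The semistable locus $U_0\subset\Aff^A$ of $\lambda_0$ is a finite union of sets $\{x^E\ne0\}$ with $\la l,E\ra=0$.

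For $y\in\RR\setminus(\eta/2+\ZZ)$, let
\[
\cD_y=\{D\in\ZZ^A\mid|\la l,D\ra-y|<\eta/2\}.
\]
Let $\WW_y\subset\QCoh([U_0/G])$ be the localizing subcategory generated by the $\cO(D)$ with $D\in\cD_y$. The restrictions $\res_\pm\colon\WW_y\to\QCoh(\XB_{\Sigma_\pm})$ are equivalences \cite{Seg,HL,BFK}, and $\res_+\circ\res_-^{-1}$ is the \emph{window equivalence}.

The usual proof works over any field. The set $U_{\Sigma_\pm}$ is the complement in $U_0$ of the locus where all $x_a$ with $\pm l_a>0$ vanish. Local cohomology along this locus lives in $l$-degrees of absolute value at least $\eta$, which gives full faithfulness. The Koszul complex on these $x_a$ gives generation.

\subsection{Microsupport}

We write $\Sh(Z)$ for the unbounded derived category of sheaves of $\Bbbk$-vector spaces on a manifold $Z$. We write $\dSS$ for the microsupport minus the zero section. The following facts are standard; see \cite{RS,Kuo} for the unbounded setting. Below, $I$ is an open interval with cotangent coordinates $(s,\tau)$, and $\pr\colon Z\times I\to Z$ is the projection.

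\begin{enumerate}[(S1)]
\item The microsupport bounds for proper direct image and non-characteristic inverse image hold. For non-characteristic $i$ we have $i^!\cong i^*\otimes\omega_i$. If $\dSS(\cF)\cap\dSS(\cG)=\emptyset$, then $\MS(\sHom(\cF,\cG))\subset\MS(\cG)-\MS(\cF)$. A sheaf is locally constant along the fibers of a submersion exactly when its microsupport annihilates them \cite[\S5.4]{KS}. The microsupport of a colimit lies in the closure of the union of the microsupports \cite[Exercise V.7]{KS}.
\item Let $Z$ be closed and $0\in I$. Let $\varphi_s$ be the flow of a smooth Hamiltonian $H_s$ on $T^*Z$ minus the zero section, homogeneous of degree one. Every $\cF\in\Sh(Z)$ extends to some $\cK\in\Sh(Z\times I)$ with $\cK_0=\cF$ and
\[
\dSS(\cK)=\{(\varphi_s(p),s,-H_s(\varphi_s(p)))\mid p\in\dSS(\cF),\ s\in I\}.
\]
See \cite[Proposition 3.12]{GKS}. We call $\cK$ the \emph{trace} of $\cF$. Hamilton's equations are $\dot\theta=\partial_\xi H$ and $\dot\xi=-\partial_\theta H$.
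\item If $\cK\in\Sh(Z\times I)$ has $\MS(\cK)\subset\{\tau\le0\}$, then $\pr_!(\cK_{Z\times(s,s']})=0$ for $s<s'$ in $I$. This is the microlocal cut-off lemma \cite[Proposition 5.2.3]{KS}; compare \cite[Proposition 4.8]{GKS}.
\item If a smooth function on an open subset of $T^*Z$ vanishes on $\MS(\cF)$, then $\MS(\cF)$ is invariant there under its Hamiltonian flow \cite[Proposition 6.5.2 and Theorem 6.5.4]{KS}.
\end{enumerate}

\section{Stops from Laurent polynomials}\label{sec:stops}

\subsection{Admissible potentials}

We use coordinates $(\theta,\xi)$ on $T^*T=T\times N_\RR$. Let $\pi\colon N_\RR\to C$ be the nearest point projection and put $\rho(\xi)=|\xi-\pi\xi|$. Every function on $C$, including $h$, is extended to $N_\RR$ by composing with $\pi$.

\begin{df}\label{df:pot}
A \emph{potential} is a Lipschitz map $w\colon C\to\CC^A$, homogeneous of degree one, such that $w_a$ vanishes on the cone over every outer face not containing $a$. Set
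\[
W=\sum_aw_a(\xi)\,\ee(\la\theta,a\ra),\qquad V=\sum_aw_a(\xi)\,\ee(\la\theta,a\ra)\,a,\qquad q=\Re\la\partial_\xi W,\overline V\ra .
\]
The \emph{stop} of $w$ is $\Lambda_w=\{(\theta,\xi)\mid\xi\in C,\ W(\theta,\xi)\in\RR_{>0}\}$.

For $0<\kappa\le1$, we call $w$ \emph{$\kappa$-admissible} if $q\ge\kappa h$ for almost every $\xi\in N_\RR$ and every $\theta$. A family $(w_b)$ over a manifold $B$ is \emph{admissible} if $w_b(\xi)$ is locally Lipschitz in $(b,\xi)$ and, locally on $B$, all $w_b$ are $\kappa$-admissible for a single $\kappa$.
\end{df}

Note that $\partial_\theta W=2\pi iV$. When $W$ is smooth, the flow of $H=-\frac1{2\pi}\Im W$ therefore satisfies
\begin{equation}\label{eq:flow}
\dot\xi=\Re V,\qquad \dot W=\la\partial_\xi W,\Re V\ra-i\la\Im\partial_\xi W,V\ra=q .
\end{equation}
So $q$ is the Poisson bracket of $\Re W$ and $\Im W$, up to a constant factor.

\begin{lem}\label{lem:dir}
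Suppose that $\pi\xi$ lies in the relative interior of $\cone(F)$ for an outer face $F$. Let $v=\sum_{a\in F}v_aa$ with $v_a\in\RR$. For small $|t|$,
\[
\pi(\xi+tv)=\pi\xi+tv,\qquad h(\xi+tv)=h(\xi)+t\textstyle\sum v_a,\qquad\rho(\xi+tv)=\rho(\xi).
\]
\end{lem}
\begin{proof}
The vector $\xi-\pi\xi$ lies in the polar cone of $C$ and is orthogonal to $\pi\xi$. Since $\pi\xi\pm tv\in C$, it is orthogonal to $v$ as well. These properties characterize $\pi\xi+tv$ as the projection of $\xi+tv$. The other two formulas follow.
\end{proof}

The lemma applies to $v=\Re V$ and $v=\Im V$. Thus $q$ can be computed at $\pi\xi$, using only derivatives along $N_F$.

\begin{example}\label{ex:trop}
For a phase $\Sigma$ and $\gamma\in\RR^A$, the \emph{tropical potential} is $w^{\Sigma,\gamma}_a=\ee(\gamma_a)\,m^\Sigma_a$. Suppose that $\pi\xi$ is in the relative interior of $\sigma\in\Sigma$. For $a\in\sigma$, the derivative of $m^\Sigma$ in the direction $a$ is the $a$-th basis vector. Hence $q=\sum_am_a^\Sigma=h$, and these potentials form a $1$-admissible family over $\RR^A$.
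\end{example}

\subsection{The potential of a Laurent polynomial}

Let $c\in\CC^A$ be nonzero at the vertices of all outer faces. This holds for $c\in\cU$. For $\xi\in C$, let $m^c(\xi)$ minimize the strictly convex function $\sum_{c_a\ne0}m_a\log(m_a/|c_a|)$ on the polytope
\[
\{m\ge0\mid Am=\xi,\ \textstyle\sum m_a=h(\xi),\ m_a=0\text{ if }c_a=0\}.
\]
Put $w^c_a=m^c_a\,c_a/|c_a|$, and $w^c_a=0$ if $c_a=0$. We write $W_c,V_c,q_c,\Lambda_c$ for the associated objects.

If $\xi$ lies in the relative interior of $\cone(F)$, then $w^c(\xi)$ is supported on $F$. Lagrange multipliers give a unique $x\in N_F^*$ with
\begin{equation}\label{eq:moment}
w^c_a(\xi)=c_ae^{\la x,a\ra}\quad(a\in F),\qquad \xi=\sum_{a\in F}|c_a|e^{\la x,a\ra}a .
\end{equation}
Every $x\in N_F^*$ arises in this way. This is the familiar inverse of the moment map. With $z^a=e^{\la x,a\ra}\ee(\la\theta,a\ra)$ we have $W_c=\sum_{a\in F}c_az^a$ and $V_c=\sum_{a\in F}c_az^aa$. It follows that
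\begin{equation}\label{eq:equiv}
W_{z\cdot c}(\theta,\xi)=W_c(\theta+\vartheta,\xi)\qquad\text{if $z\in T_\CC$ has argument $\vartheta\in T$}.
\end{equation}

\begin{prop}\label{prop:alg}
The map $w^c$ is a potential whose Lipschitz constant is bounded in terms of $A$ alone. It satisfies
\begin{equation}\label{eq:q}
h\,q_c\ge|V_c|^2/\max_a|a|^2 .
\end{equation}
The set $\cU$ is open, and $(w^c)_{c\in\cU}$ is an admissible family.
\end{prop}
\begin{proof}
On each $\cone(F)$ the polytopes above vary continuously with $\xi$. The minimizer is unique, so $w^c$ is continuous. It is homogeneous by \eqref{eq:moment}.

On the relative interior of $\cone(F)$, consider the positive definite map
\[
Q=\sum_{a\in F}m^c_a\,a\otimes a\colon N_F^*\to N_F.
\]
Differentiating \eqref{eq:moment} gives $d\xi=Q\,dx$, so
\begin{equation}\label{eq:dw}
dw^c_a=w^c_a\,\la Q^{-1}d\xi,a\ra .
\end{equation}
By Cramer's rule and the Cauchy--Binet formula, $(m^c_a\la Q^{-1}v,a\ra)_{a\in F}$ is a weighted average of the coordinate vectors of $v$ in the bases $J\subset A\cap F$ of $N_F$. The weights are proportional to $\det(J)^2\prod_{a\in J}m^c_a$. (This is a known property of weighted least squares \cite{BT}.) Hence
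\begin{equation}\label{eq:bounded}
m^c_a\,|\la Q^{-1}v,a\ra|\le K|v|\qquad(v\in N_F),
\end{equation}
where $K$ depends only on $A$. This gives the Lipschitz bound on each $\cone(F)$, and so on the convex set $C$.

Now fix $\xi$ and vary $c$. Then
\[
Q\,dx=-\sum_{a\in F}e^{\la x,a\ra}\,d|c_a|\;a,\qquad dw^c_a=e^{\la x,a\ra}dc_a+w^c_a\la dx,a\ra .
\]
The numbers $e^{\la x,a\ra}$ attain their maximum at a vertex $a'$ of $F$, where $e^{\la x,a'\ra}\le h(\xi)/|c_{a'}|$. Together with \eqref{eq:bounded}, this shows that $w^c(\xi)$ is locally Lipschitz in $(c,\xi)$.

By \eqref{eq:dw}, the restriction of $\partial_\xi W_c$ to $N_F$ is $Q^{-1}V_c$. So $q_c=\la Q^{-1}V_c,\overline V_c\ra$. Since $\|Q\|\le h\max|a|^2$, we obtain \eqref{eq:q}. Finally, $c\in\cU$ exactly when $V_c$ has no zero on the compact set $T\times\{\xi\in C\mid h(\xi)=1\}$. This condition is open, and with \eqref{eq:q} it gives a locally uniform $\kappa$.
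\end{proof}

\subsection{Large radius regions and walls}

Write $c(\lambda,\gamma)_a=e^{-\lambda_a}\ee(\gamma_a)$. For $c=c(\lambda,\gamma)$, the vector $m^c(\xi)$ minimizes $\la\lambda,m\ra+\sum m_a\log m_a$. When $h(\xi)=1$ the second term lies in $[-\log d,0]$. For any phase $\Sigma$, the vector $m^\Sigma(\xi)$ is a competitor. Therefore
\begin{equation}\label{eq:entropy}
\la\lambda,m^c(\xi)-m^\Sigma(\xi)\ra\le\log d\qquad(h(\xi)=1).
\end{equation}

\begin{lem}\label{lem:large}
For each phase $\Sigma$ there are $\lambda_\Sigma\in\cA_\Sigma$ and $\kappa>0$ with the following property. Let $(\lambda,\gamma)$ lie in
\[
\widetilde\cR_\Sigma=(\lambda_\Sigma+\cA_\Sigma)\times\RR^A.
\]
Then $c=c(\lambda,\gamma)$ lies in $\cU$, and $(1-s)w^c+s\,w^{\Sigma,\gamma}$ is $\kappa$-admissible for all $s\in[0,1]$.
\end{lem}
\begin{proof}
Fix $\lambda'\in\cA_\Sigma$ and take $\lambda_\Sigma=t\lambda'$. For $h(\xi)=1$, \eqref{eq:entropy} and the definition of $\cA_\Sigma$ give
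\[
0\le\la\lambda',m^c(\xi)-m^\Sigma(\xi)\ra\le t^{-1}\log d.
\]
The continuous function $m\mapsto\la\lambda',m-m^\Sigma(Am)\ra$ on the standard simplex vanishes only where $m=m^\Sigma(Am)$. By compactness, $w^c-w^{\Sigma,\gamma}=o(1)h$ as $t\to\infty$, uniformly on $\widetilde\cR_\Sigma$.

The generators of each cone of $\Sigma$ are linearly independent. So $|V|/h$ is bounded away from zero for the tropical potential, and hence for $w^c$ once $t$ is large. Thus $c\in\cU$, and \eqref{eq:q} gives $q_c\ge2\kappa h$ for some $\kappa\le\frac12$ independent of $t$.

The function $q$ is bilinear in $\partial_\xi W$ and $V$. The two derivatives $\partial_\xi W$ are uniformly bounded, and the two functions $V$ differ by $o(1)h$. Hence the convex combination has $q=(1-s)q_c+sh+o(1)h$. This is at least $\kappa h$ for large $t$.
\end{proof}

The image $\cR_\Sigma$ of $\widetilde\cR_\Sigma$ in $\cU$ is the \emph{large radius region} of $\Sigma$, and $\widetilde\cR_\Sigma$ is its universal cover.

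Next take a wall as in Section \ref{sec:windows}. Choose $\lambda_1\in\RR^A$ with $\la l,\lambda_1\ra=1$. Fix $y\notin\eta/2+\ZZ$ and put $\Gamma_y=\{\gamma\in\RR^A\mid\la l,\gamma\ra=y\}$.

\begin{lem}\label{lem:wall}
Choose $s_0$ large, then $t$ large, and put $\lambda(s)=t\lambda_0+s\lambda_1$. Then $\lambda(\pm s_0)\in\lambda_{\Sigma_\pm}+\cA_{\Sigma_\pm}$, and $c(\lambda(s),\gamma)\in\cU$ for all $|s|\le s_0$ and $\gamma\in\Gamma_y$.
\end{lem}
\begin{proof}
Near $\lambda_0$ the two chambers are the half-spaces $\pm l>0$. So the first claim holds if $s_0>|\la l,\lambda_{\Sigma_\pm}\ra|$ and $t$ is large.

Suppose that the second claim fails along a sequence $t_j\to\infty$, at coefficients $c^{(j)}$. Choose zeros $(\theta_j,\xi_j)$ of $V_{c^{(j)}}$ with $\xi_j\in C$ and $h(\xi_j)=1$. The vectors
\[
v^{(j)}_a=w^{c^{(j)}}_a(\xi_j)\,\ee(\la\theta_j,a\ra)
\]
satisfy $Av^{(j)}=0$ and $\sum|v^{(j)}_a|=1$. Pass to a limit $v$ and put $m_a=|v_a|$.

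Dividing \eqref{eq:entropy} by $t_j$ gives $\la\lambda_0,m\ra\le\la\lambda_0,m^{\Sigma_+}(Am)\ra$. Since $\lambda_0$ lies in the closure of $\cA_{\Sigma_+}$, the vector $m$ minimizes $\lambda_0$ on $\{m'\ge0\mid Am'=Am\}$. By linear programming duality, $\lambda_0\in M_\RR+\RR^{A\setminus\supp m}$. This subspace is annihilated by $v$, and it contains $l^\perp$ by genericity. So $v$ is a nonzero complex multiple of $l$.

For large $j$, formula \eqref{eq:moment} and $Al=0$ now give
\[
\prod_{l_a\ne0}(v^{(j)}_a)^{l_a}=\prod_{l_a\ne0}(c^{(j)}_a)^{l_a}\in\RR_{>0}\,\ee(y).
\]
Since $\sum l_a=0$, the left side tends to $\prod l_a^{l_a}$, a real number of sign $(-1)^\eta$. Hence $y\in\eta/2+\ZZ$, a contradiction.
\end{proof}

\section{The local system of categories}\label{sec:local}

Let $(w_b)_{b\in B}$ be an admissible family, and write $(\theta,\xi,b,\beta)$ for points of $T^*(T\times B)$. Define
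\[
\cC(B)=\{\cF\in\Sh(T\times B)\mid(\theta,\xi)\in\Lambda_{w_b}\text{ for all }(\theta,\xi,b,\beta)\in\dSS(\cF)\}.
\]
The condition is local on $B$, so $\cC$ is a sheaf of categories. It forces $\xi\ne0$ on $\dSS(\cF)$. Pullback along any smooth map $B'\to B$ is therefore non-characteristic, and it preserves the condition. In particular, the restriction $\cF_b$ to $T\times\{b\}$ lies in the category $\cC_b$ defined by the single potential $w_b$.

\begin{thm}\label{thm:inv}
Let $(w_b)_{b\in B}$ be an admissible family.
\begin{enumerate}[(a)]
\item The sheaf $\cC$ is locally constant. If $B$ is contractible, then $\cC(B)\to\cC_b$ is an equivalence for every $b$.
\item If every $w_b$ is $\kappa$-admissible, then $W\ge\sqrt\kappa\,h$ on $\dSS(\cF)$ for every $\cF\in\cC(B)$.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section.

\subsection{Morphisms in families}

Call $\cF\in\Sh(T\times B)$ \emph{non-characteristic} if $\xi\ne0$ on $\dSS(\cF)$. Call two such sheaves \emph{separated} if their sets $\dSS$ have disjoint images under the map that forgets $\beta$. Let $\cH(\cF,\cG)$ be the direct image of $\sHom(\cF,\cG)$ to $B$.

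\begin{lem}\label{lem:sep}
If $\cF$ and $\cG$ are non-characteristic and separated, then $\cH(\cF,\cG)$ is locally constant. The natural map $\cH(\cF,\cG)_b\to\Hom(\cF_b,\cG_b)$ is an isomorphism.
\end{lem}
\begin{proof}
By (S1), $\MS(\sHom(\cF,\cG))\subset\MS(\cG)-\MS(\cF)$. So $\sHom(\cF,\cG)$ is non-characteristic. Since $T$ is compact, $\cH(\cF,\cG)$ has microsupport in the zero section.

Let $i$ be the inclusion of $T\times\{b\}$. We always have $i^!\sHom(\cF,\cG)\cong\sHom(i^*\cF,i^!\cG)$. As $i$ is non-characteristic for both $\cG$ and $\sHom(\cF,\cG)$, the same holds with $i^*$ in place of $i^!$. Now apply proper base change.
\end{proof}

Let $I=(s_-,s_+)$, and let $\cK\in\Sh(T\times B\times I)$ have microsupport in $\{\tau\le0\}$. By (S3), $\cK_s\cong\pr_!(\cK_{(s_-,s)})[1]$, where the subscript restricts the last factor. This gives \emph{continuation maps}
\[
\cK_s\to\cK_{s'}\to\cK_+:=\pr_!\cK[1]=\colim_{s\to s_+}\cK_s\qquad(s<s').
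\]
They commute with restriction to $b\in B$. If $\cK$ extends past $s_+$ with $\tau\le0$, then $\cK_+=\cK_{s_+}$.

\begin{lem}\label{lem:cont}
Suppose also that $\cK$ and $\pr^*\cG$ are non-characteristic and separated as families over $B\times I$. Then for all $s\in I$ and $b\in B$ the maps
\[
\cH(\cK_+,\cG)\to\cH(\cK_s,\cG),\qquad\Hom((\cK_+)_b,\cG_b)\to\Hom((\cK_s)_b,\cG_b)
\]
are isomorphisms.
\end{lem}
\begin{proof}
We have $\pr^!=\pr^*[1]$. By adjunction, $\cH(\cK_+,\cG)$ and $\cH(\cK_s,\cG)$ are the direct images of $\cH(\cK,\pr^*\cG)$ from $B\times I$ and from $B\times(s_-,s)$ respectively. This sheaf is locally constant by Lemma \ref{lem:sep}, so the two direct images agree. For the second map, apply the same argument after restricting to $b$.
\end{proof}

\subsection{Smoothing}

Until Section \ref{sec:proofinv}, let $B$ be a flat compact torus, possibly a point, and let all $w_b$ be $\kappa$-admissible. Constants implied by $O(\cdot)$ depend only on $A$ and on a Lipschitz bound for the family over $\{|\xi|\le1\}$. On the cone $\Omega=\{\xi\ne0\mid\rho\le h\}$, the functions $|\xi|$ and $h$ are comparable.

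Fix a smooth probability density $\chi$ supported in the unit ball. For $f=w_a$ or $f=h$, put
\[
f^\delta(b,\xi)=\int f(b+\delta b',\,\xi+\delta|\xi|\xi')\,\chi(b',\xi')\,db'\,d\xi' .
\]
This function is homogeneous in $\xi$, and it is smooth for $\xi\ne0$ and $\delta>0$. We have $f^\delta=f+O(\delta|\xi|)$. Both $\partial_\delta f^\delta$ and $\partial_bf^\delta$ are $O(|\xi|)$. Moreover, $\partial_\xi f^\delta$ is the corresponding average of $\partial_\xi f$, up to $O(\delta)$.

Define $W^\delta,V^\delta,q^\delta$ from $w^\delta$. On the region over which we average, $V$ differs from $V^\delta(\theta,b,\xi)$ by $O(\delta|\xi|)$. Since $q$ is linear in the bounded function $\partial_\xi W$, it follows that $q^\delta$ is the average of $q$ up to $O(\delta|\xi|)$. Hence
\begin{equation}\label{eq:qdelta}
q^\delta\ge\kappa h-O(\delta|\xi|).
\end{equation}

We also need a positive flow that moves the stop off itself. Let $h'=h^{\delta_0}\ge0$. Its flow is
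\[
\psi_r(\theta,\xi,b,\beta)=(\theta+r\,dh'(\xi),\xi,b,\beta).
\]

\begin{lem}\label{lem:reeb}
Let $0<\eps\le1$. If $\delta_0$ is small in terms of $\eps$ and the Lipschitz bound, then $h'\ge h/2$ on $\Omega$. Moreover, if $p$ has $\xi\in\Omega$ and $\Re W(p)\ge0$, then
\[
\Im W(\psi_{-r}p)\le|\Im W(p)|-r\,\bigl(4\Re W(p)-\eps h\bigr)\qquad(0\le r\le\tfrac14).
\]
\end{lem}
\begin{proof}
The first claim is clear. For each $a$ there are two cases. Either $w_a(\xi)=O(\delta_0|\xi|)$, or $w_a$ has no zero on the ball of radius $\delta_0|\xi|$ about $\xi$. In the second case Lemma \ref{lem:dir} gives $\la dh,a\ra=1$ almost everywhere on that ball, so $\la dh'(\xi),a\ra=1+O(\delta_0)$. Summing over $a$ gives
\[
W(\psi_{-r}p)=\ee(-r)W(p)+O(\delta_0r|\xi|).
\]
Now use $\sin2\pi r\ge4r$.
\end{proof}

The Hamiltonians below are defined only for $\xi\neq0$. The ratio $|\beta|/|\xi|$ will be bounded along all the trajectories we use. To apply (S2), we multiply the Hamiltonian by a cutoff function of $|\beta|/|\xi|$ that does not change these trajectories.

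\subsection{Uniqueness of extensions}

Let $\cC^\eps(B)\subset\cC(B)$ consist of the sheaves with $W\ge\eps h$ on $\dSS$. By compactness, each object of $\cC(B)$ lies in some $\cC^\eps(B)$ and has $|\beta|/|\xi|$ bounded on $\dSS$.

Fix $\eps$, and choose $\delta_0$ as in Lemma \ref{lem:reeb}. For $\cF\in\cC^\eps(B)$, let $\cK$ be its trace under $\psi_r$. Then $\tau=-h'\le0$ on $\dSS(\cK)$. Put $\cF^-=\cK_{-1/8}$.

By Lemma \ref{lem:reeb}, $\Im W<0$ on $\dSS(\cK)$ for $-\frac14<r<0$. Over this interval $\cK$ is therefore separated from every $\cG\in\cC(B)$. By Lemma \ref{lem:cont}, the continuation map $\cF^-\to\cF$ induces isomorphisms
\begin{equation}\label{eq:push}
\cH(\cF,\cG)\cong\cH(\cF^-,\cG),\qquad\Hom(\cF_b,\cG_b)\cong\Hom(\cF^-_b,\cG_b).
\end{equation}

\begin{prop}\label{prop:unique}
For $\cF,\cG\in\cC(B)$, the sheaf $\cH(\cF,\cG)$ is locally constant. The natural map $\cH(\cF,\cG)_b\to\Hom(\cF_b,\cG_b)$ is an isomorphism.
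\end{prop}
\begin{proof}
The sheaves $\cF^-$ and $\cG$ are separated. Combine Lemma \ref{lem:sep} with \eqref{eq:push}.
\end{proof}

\subsection{Existence of extensions}

\begin{prop}\label{prop:exist}
Let $0<\eps\le\sqrt\kappa$. There is $\nu>0$, depending only on $\eps$, $A$ and the Lipschitz bound, with the following property. Suppose that $|W_b-W_{b'}|\le\nu h$ for all $b,b'\in B$. Then for each $b_0\in B$ and $\cE\in\cC^\eps_{b_0}$ there is $\cF\in\cC^{\sqrt\kappa}(B)$ with $\cF_{b_0}\cong\cE$.
\end{prop}
\begin{proof}
Throughout the proof, $\nu$ is taken small compared with $\eps^2$. Put $\delta_s=\nu e^{-s}$, and let $\varphi_s$ be the flow on $T^*(T\times B)$ of
\[
H_s=-\tfrac1{2\pi}\Im W^{\delta_s}.
\]
This flow fixes $b$, and $|\dot\xi|+|\dot\beta|=O(|\xi|)$.

\emph{Step 1: the flow contracts onto the stop.} Consider a trajectory that starts in $\dSS(\cE\boxtimes\Bbbk_B)$, and write $W^{\delta_s}/h=u+iv$ along it. At $s=0$ we have $\rho=0$, $\beta=0$, $u\ge\eps-O(\nu)$ and $v=O(\nu)$.

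Suppose that the trajectory is still in $\Omega$. By \eqref{eq:flow},
\[
\dot\xi=\Re V+O(\delta_sh),\qquad \tfrac d{ds}W^{\delta_s}=q^{\delta_s}+O(\delta_sh).
\]
The functions $h$ and $\rho$ are Lipschitz. So Lemma \ref{lem:dir} gives $\dot h=(u+O(\delta_s))h$ and $\dot\rho=O(\delta_sh)$ for almost every $s$. Together with \eqref{eq:qdelta}, this yields
\begin{align*}
\dot u&\ge\kappa-u^2-O(\delta_s), & \dot v&=-uv+O(\delta_s),\\
\tfrac d{ds}(\rho/h)&=-u\,\rho/h+O(\delta_s), & \tfrac d{ds}(|\beta|/h)&\le-(u-O(\delta_s))\,|\beta|/h+O(1).
\end{align*}
Since $\eps^2\le\kappa$, the first inequality keeps $u\ge\eps/2$. Integrating the other three gives
\begin{equation}\label{eq:decay}
|v|+\rho/h=O(\nu e^{-\eps s/2}),\qquad|\beta|/h=O(1/\eps).
\end{equation}
In particular the trajectory never leaves $\Omega$. The first inequality also shows that $\liminf_{s\to\infty}u\ge\sqrt\kappa$, uniformly over all these trajectories.

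\emph{Step 2: a positive isotopy that avoids the stop.} Put $g(s)=\frac18e^{-\eps s/2}$, and let $\cE^-\in\Sh(T)$ be the sheaf in \eqref{eq:push} for the single parameter $b_0$. Let $\cK$ be the trace of $\cE^-\boxtimes\Bbbk_B$ under the isotopy $\psi_{-g(s)}\circ\varphi_s\circ\psi_{1/8}$. At time $s$, every point of $\dSS(\cK)$ lies over $\psi_{-g(s)}p$ for some point $p$ of a trajectory from Step 1.

The Hamiltonian of the isotopy at this point is
\[
\tfrac\eps2\,g(s)\,h'-\tfrac1{2\pi}vh\ \ge\ \bigl(\tfrac\eps{32}-O(\nu)\bigr)e^{-\eps s/2}h>0 .
\]
So $\tau<0$ on $\dSS(\cK)$. Next, we have $\Re W(p)\ge\frac38\eps h$. Hence Lemma \ref{lem:reeb} and \eqref{eq:decay} give
\[
\Im W(\psi_{-g(s)}p)\le\bigl(O(\nu)-\tfrac\eps{16}\bigr)e^{-\eps s/2}h<0 .
\]
Both strict inequalities hold for $s\ge0$. By compactness they hold on an open interval $I\supset[0,\infty)$, to which we restrict $\cK$.

\emph{Step 3: the limit.} Let $\cF=\cK_+=\colim_s\cK_s$. By (S1), every point of $\dSS(\cF)$ is a limit of points of $\dSS(\cK_{s_j})$ with $s_j\to\infty$. Since $g(s)\to0$, Step 1 shows that such a point satisfies
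\[
\rho=0,\qquad|\beta|=O(h/\eps),\qquad\Im W=0,\qquad\Re W\ge\sqrt\kappa\,h.
\]
So $\cF\in\cC^{\sqrt\kappa}(B)$.

By Step 2, the restriction of $\cK$ to $b_0$ is separated from every $\cG\in\cC_{b_0}$. Lemma \ref{lem:cont} and \eqref{eq:push} now give isomorphisms
\[
\Hom(\cF_{b_0},\cG)\cong\Hom(\cE^-,\cG)\cong\Hom(\cE,\cG),
\]
natural in $\cG$. Both $\cF_{b_0}$ and $\cE$ lie in $\cC_{b_0}$, so they are isomorphic by the Yoneda lemma.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:inv} and Theorem \ref{thm:A}}\label{sec:proofinv}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
Applying Proposition \ref{prop:exist} to a point gives $\cC_b=\cC_b^{\sqrt\kappa}$.

Now let $B$ be any manifold, of dimension $k$. In a chart at $b_0\in B$, consider the map
\[
(\RR/2\pi\ZZ)^k\to B,\qquad(t_1,\dots,t_k)\mapsto b_0+r(\sin t_1,\dots,\sin t_k).
\]
It maps an open subset of the torus diffeomorphically onto an open cube $B_r$ around $b_0$. Pull back along this map. Proposition \ref{prop:unique} then shows that, for objects of $\cC$ over any open set $B'$, the sheaf $\cH(\cF,\cG)$ is locally constant with stalks $\Hom(\cF_b,\cG_b)$. So $\cC(B')\to\cC_b$ is fully faithful whenever $B'$ is contractible and $b\in B'$.

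As $r\to0$, the pulled back families have bounded Lipschitz constants. For small $r$ they therefore satisfy the hypothesis of Proposition \ref{prop:exist} with $\eps=\sqrt\kappa$. Hence $\cC^{\sqrt\kappa}(B_r)\to\cC_b$ is essentially surjective for every $b\in B_r$.

It follows that $\cC(B')\to\cC_b$ is an equivalence for all convex open $B'\subset B_r$ and all $b\in B'$. It also follows that $\cC(B_r)=\cC^{\sqrt\kappa}(B_r)$, which is (b). Thus $\cC$ is locally constant. A locally constant sheaf on a manifold is a functor from its homotopy type \cite[Theorem A.4.19]{Lur}, which completes (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:alg} and Theorem \ref{thm:inv}, the categories $\cC_c$ form a local system on $\cU$. They are presentable, since $\cC_c=\cC_c^{\sqrt\kappa}$ is defined by a closed microsupport condition.

It remains to descend to the quotient. A map from a manifold $B$ to $\FIPS$ is a principal $T_\CC$-bundle $E\to B$ with an equivariant map $c\colon E\to\cU$. The quotient $\overline E=E/\Hom(N,\RR_{>0})$ is a principal $T$-bundle. By \eqref{eq:equiv}, the function $(e,\xi)\mapsto W_{c(e)}(0,\xi)$ descends to its vertical cotangent bundle $\overline E\times N_\RR$. In any local trivialization this function comes from an admissible family.

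The condition defining $\cC(B)$ involves only the vertical part of a covector. It therefore defines a subcategory of $\Sh(\overline E)$. These subcategories are compatible with pullback in $B$, and they are locally constant by Theorem \ref{thm:inv}. This is a local system on the stack $\FIPS$.
\end{proof}

The descent is easy to see on fundamental groups. The group $\pi_1(\FIPS)$ is the quotient of $\pi_1(\cU)$ by the image of $\pi_1(T_\CC)=M$. Along the loop given by $\mu\in M$, the flat section through $\cF$ is $\cF(\theta+s\mu)$, which returns to $\cF$ at $s=1$.

\section{Applications}\label{sec:appl}

\subsection{Large radius limits}

Appendix \ref{app} constructs a functor $\Mir_\Sigma\colon\QCoh(\XB_\Sigma)\to\Sh(\RR^A/M)$ with stalks
\begin{equation}\label{eq:stalk}
\Mir_\Sigma(\cE)_\phi=\Hom(\cO(\lfloor\phi\rfloor),\cE)\qquad(\phi\in\RR^A).
\end{equation}
Let $\alpha\colon T\times\RR^A\to\RR^A/M$ be the map $(\theta,\gamma)\mapsto\theta+\gamma$. By Proposition \ref{prop:hms}, $\alpha^*\Mir_\Sigma$ is an equivalence onto the category $\cC(\RR^A)$ of the tropical family $w^{\Sigma,\gamma}$.

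\begin{proof}[Proof of Theorem \ref{thm:B}]
Extend the interpolation of Lemma \ref{lem:large} to all $s\in\RR$ by making it constant for $s\le0$ and for $s\ge1$. This is an admissible family over $\widetilde\cR_\Sigma\times\RR$, and it is $\ZZ^A$-periodic in $\gamma$. By Theorem \ref{thm:inv}, it identifies our local system on $\cR_\Sigma$ with the pullback of the tropical one on $\RR^A/\ZZ^A$. Over $\RR^A$, the latter is trivialized by $\alpha^*\Mir_\Sigma$.

The pullback of $\Mir_\Sigma(\cE)$ under $\phi\mapsto\phi+D$ is naturally $\Mir_\Sigma(\cE\otimes\cO(-D))$. So transport from $\gamma$ to $\gamma+D$ acts by $-\otimes\cO(-D)$.
\end{proof}

\subsection{Equivalences between chambers}

The idea is that a cotangent fiber misses every stop along the path if all monomials have positive imaginary part on it. The stalk at that point is then unchanged by transport. Such points lie in the complement of the lopsided coamoeba \cite{FJ}, and their stalks turn out to be corepresented by the line bundles of the window.

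\begin{proof}[Proof of Theorem \ref{thm:C}]
Write $\XB_\pm=\XB_{\Sigma_\pm}$, and let $\Psi\colon\QCoh(\XB_-)\to\QCoh(\XB_+)$ be the transport.

Take $\lambda(s)$ from Lemma \ref{lem:wall}. For $|s|\le s_0$ put $m^s=m^{c(\lambda(s),0)}$. For $\pm s\ge s_0+1$ put $m^s=m^{\Sigma_\pm}$, and interpolate linearly in between. By Lemmas \ref{lem:large} and \ref{lem:wall}, the potentials $w_a=\ee(\gamma_a)m^s_a$ form an admissible family over the contractible space $\RR\times\Gamma_y$.

By Theorem \ref{thm:inv}, each $\cE\in\QCoh(\XB_-)$ determines a sheaf $\cF(\cE)\in\cC(\RR\times\Gamma_y)$, functorially in $\cE$. Its restrictions to $s\ll0$ and $s\gg0$ are $\alpha^*\Mir_{\Sigma_-}(\cE)$ and $\alpha^*\Mir_{\Sigma_+}(\Psi\cE)$. In particular, $\Psi$ does not depend on $\gamma\in\Gamma_y$.

\emph{Step 1: objects of the window.} The function $l$ maps the cube $(0,\frac12)^A$ onto the interval $(-\eta/2,\eta/2)$. So for each $D\in\cD_y$ we can choose $\gamma\in\Gamma_y\cap(D+(0,\frac12)^A)$. At $\theta=0$ we then have
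\[
\Im W=\sum_am^s_a(\xi)\sin2\pi\gamma_a>0\qquad\text{for all $s$ and all }\xi\in C\setminus\{0\}.
\]
Hence $\dSS(\cF(\cE))$ has no point over the line $\{0\}\times\RR\times\{\gamma\}$, and $\cF(\cE)$ is constant along this line. Comparing the two ends by \eqref{eq:stalk} gives isomorphisms
\[
t_D\colon\Hom_{\XB_-}(\cO(D),\cE)\to\Hom_{\XB_+}(\cO(D),\Psi\cE),
\]
natural in $\cE$. Since $\Psi$ is an equivalence, the Yoneda lemma gives an isomorphism $u_D\colon\cO(D)\to\Psi\cO(D)$ with $t_D(f)=\Psi(f)u_D$.

\emph{Step 2: morphisms of the window.} Let $\cJ$ be the direct image of the structure sheaf of the open torus in $\XB_\pm$. In both phases it corresponds to the graded module $S'=\Bbbk[x_a^{\pm1}\mid a\in A]$. So $\Mir_{\Sigma_-}(\cJ)=\Mir_{\Sigma_+}(\cJ)$, and this sheaf is locally constant.

Its pullback under $(\theta,s,\gamma)\mapsto\theta+\gamma$ is an object of $\cC(\RR\times\Gamma_y)$, which must be $\cF(\cJ)$. This identifies $\Psi\cJ$ with $\cJ$. Under this identification, $t_D$ is the identity of $\Hom(\cO(D),\cJ)=S'_{-D}$.

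Let $D,D'\in\cD_y$ and $f\in S_{D'-D}$, viewed as a map $\cO(D)\to\cO(D')$ on either phase. Let $\iota\colon\cO(D')\to\cJ$ be the injection given by $x^{-D'}$. Then
\[
\Psi(\iota)\,\Psi(f)\,u_D=t_D(\iota f)=\iota f=t_{D'}(\iota)f=\Psi(\iota)\,u_{D'}\,f .
\]
The map $\Psi(\iota)=\iota\,u_{D'}^{-1}$ is an injection of sheaves. Therefore $\Psi(f)\,u_D=u_{D'}f$.

\emph{Step 3: the functor.} We finish with an argument in the style of \cite{LO}. Let $\cP$ be the ordinary $\Bbbk$-linear category with objects $D\in\cD_y$ and morphism spaces $S_{D'-D}$. Let $\WW'\subset\QCoh([\Aff^A/G])$ be the localizing subcategory generated by the free modules $S(D)$ with $D\in\cD_y$. These are compact and have no higher Ext groups. So $\WW'$ is the derived category of $\cP$-modules, and a colimit-preserving functor on $\WW'$ is determined by its restriction to $\cP$.

Let $j\colon[U_0/G]\to[\Aff^A/G]$ be the inclusion, and consider the functors $\Psi\res_-j^*$ and $\res_+j^*$ on $\WW'$. Both send $\cP$ to line bundles, by Step 1. There are no negative Ext groups between line bundles, so both restrictions to $\cP$ are determined by the underlying ordinary functors. These are isomorphic by Step 2. Hence
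\begin{equation}\label{eq:win}
\Psi\res_-j^*\cong\res_+j^*\qquad\text{on }\WW'.
\end{equation}

Finally, $j_*j^*S(D)$ is a finite \v Cech complex with terms $S[x^{-E}](D)=\colim_kS(D+kE)$, where $\la l,E\ra=0$. If $D\in\cD_y$, these terms lie in $\WW'$. Thus $j_*$ maps $\WW_y$ into $\WW'$. Composing \eqref{eq:win} with $j_*$ and using $j^*j_*\cong\mathrm{id}$, we get $\Psi\res_-\cong\res_+$ on $\WW_y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Theorem \ref{thm:A} gives an action of the fundamental groupoid of $\FIPS$ by equivalences. Equivalences preserve compact objects. Theorem \ref{thm:B} identifies the compact objects at large radius with $D^b(\XB_\Sigma)$, and Theorems \ref{thm:B} and \ref{thm:C} identify the required functors.
\end{proof}

Two further consequences follow from known results. First, consider the loop that crosses a wall at $y$ and returns at $y+1$. It acts by a window shift, which over $\CC$ is the twist of a spherical functor or its inverse \cite{HLSh}. Second, by the mirror equivalence of \cite[Theorem A.3]{BHH}, the group $\pi_1(\FIPS)$ acts on the derived partially wrapped Fukaya category of $T^*T$ with the FLTZ stop of any phase.

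\subsection{Examples}

\begin{example}[The $A_{n-1}$ singularity]
Let $A=\{(1,0),\dots,(1,n)\}$. Then $\cU$ is the space of polynomials of degree $n$ with distinct nonzero roots. So $\pi_1(\cU)=\ZZ\times\mathcal B_{n,1}$, where $\mathcal B_{n,1}$ is the annular braid group. The loop $c=(1,0,\dots,0,\ee(s))$ rotates the roots by one step. Along it, $w^c$ is the tropical potential of $[\Aff^2/\mu_n]$, so it acts by $-\otimes\cO(-D_{(1,n)})$. This agrees with the action of the annular generator in \cite{BHH}.
\end{example}

\begin{example}[Hypersurfaces in projective space]
Let $A$ be the set of exponents of all monomials of degree $k$ in $n$ variables, in the lattice that they generate. Then $\cU$ is the space of forms of degree $k$ whose restrictions to all nonzero coordinate subspaces are nonsingular. One phase is $[\Aff^n/H]$, where $H=\{g\in\mu_k^n\mid\prod g_i=1\}$. Hence $\pi_1(\cU)$ acts on $D^b([\Aff^n/H])$ for all $n$ and $k$, and on the derived category of every projective toric crepant resolution.
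\end{example}

\begin{rem}\label{rem:sharp}
Corollary \ref{cor:D} fails without the nef hypothesis. The Hirzebruch surface $\mathbb F_3$ has rays $(1,0)$, $(0,1)$, $(-1,3)$ and $(0,-1)$. The point $a=(0,1)$ is interior to their convex hull, so $\cU=(\CC^*)^3\times\CC$. The loop that turns $c_a$ once is contractible in $\cU$. It therefore cannot act by the nontrivial line bundle $\cO(-D_a)$.
\end{rem}

\appendix
\section{Mirror symmetry for the tropical family}\label{app}

The first lemma is due to Shende \cite[\S\S3--4]{She}, with the opposite sign convention. We recall the proof because we use the explicit form of the functor. Let
\[
\widehat\Lambda=\{(\phi,\beta)\in T^*(\RR^A/M)\mid\beta\ge0,\ \phi_a\in\ZZ\text{ if }\beta_a>0\},\qquad\widehat\Lambda_\Sigma=\{(\phi,\beta)\in\widehat\Lambda\mid\supp\beta\in\Sigma\}.
\]

\begin{lem}\label{lem:cox}
There is an equivalence $\Mir_\Sigma$ from $\QCoh(\XB_\Sigma)$ to the category of sheaves on $\RR^A/M$ with microsupport in $\widehat\Lambda_\Sigma$. Its stalks are given by \eqref{eq:stalk}. The sheaf $\Mir_\Sigma(\cE)$ depends only on the complex of graded $S$-modules obtained by pushing $\cE$ forward to $[\Aff^A/G]$. Translation by $D\in\ZZ^A$ corresponds to a shift of grading.
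\end{lem}
\begin{proof}
A sheaf on $\RR$ has microsupport in the union of the zero section and $\ZZ\times\RR_{\ge0}$ exactly when it is constant on each interval $[k,k+1)$. Such a sheaf is given by its stalks at the integers, with a map from the stalk at $k$ to the stalk at $k-1$.

Take products and impose $M$-equivariance. This identifies sheaves microsupported in $\widehat\Lambda$ with complexes $\cM$ of $\ZZ^A/M$-graded $S$-modules. The stalk at $\phi$ is $\cM_{-\lfloor\phi\rfloor}=\Hom(S(\lfloor\phi\rfloor),\cM)$, and the generization maps are multiplication by the variables $x_a$.

Consider a smooth point of $\widehat\Lambda$ with $\supp\beta=J$ and $\lfloor\phi\rfloor=D$. The microstalk there is the total fiber of the cube of maps $x_a$ for $a\in J$. By the Koszul resolution, this is $\Hom\bigl((S/(x_a)_{a\in J})(D),\cM\bigr)$. So the microsupport lies in $\widehat\Lambda_\Sigma$ exactly when these complexes vanish for all $J\notin\Sigma$ and all $D$.

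The modules $(S/(x_a)_{a\in J})(D)$ with $J\notin\Sigma$ generate the complexes supported on $\Aff^A\setminus U_\Sigma$. Their right orthogonal is the image of $\QCoh(\XB_\Sigma)$ under direct image, which is fully faithful.
\end{proof}

\begin{prop}\label{prop:hms}
For the family $w^{\Sigma,\gamma}$, the functor $\alpha^*\Mir_\Sigma\colon\QCoh(\XB_\Sigma)\to\cC(\RR^A)$ is an equivalence.
\end{prop}
\begin{proof}
Write $\phi_a=\gamma_a+\la\theta,a\ra$, so that $W=\sum m^\Sigma_a(\xi)\,\ee(\phi_a)$. The pullback of $\widehat\Lambda_\Sigma$ under $\alpha$ is
\[
\{(\theta,\xi,\gamma,\beta)\mid\xi\in C,\ \beta=m^\Sigma(\xi),\ \phi_a\in\ZZ\text{ if }\beta_a>0\}.
\]
On this set $W=h$, so $\alpha^*\Mir_\Sigma$ lands in $\cC(\RR^A)$. The map $\alpha$ is a bundle with contractible fiber $M_\RR$. By (S1) and Lemma \ref{lem:cox}, it suffices to show that every $\cF\in\cC(\RR^A)$ has microsupport in this set.

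The family is $1$-admissible by Example \ref{ex:trop}, and $|W|\le h$. So Theorem \ref{thm:inv}(b) gives $W=h$ on $\dSS(\cF)$. This means that $\phi_a\in\ZZ$ on $\MS(\cF)$ wherever $m_a^\Sigma(\xi)>0$.

By (S4), on the open set $\{m^\Sigma_a>0\}$ the microsupport is invariant under adding multiples of the covector $d\phi_a$. Subtracting $t\,d\phi_a$ lowers both $m_a^\Sigma(\xi)$ and $\beta_a$ by $t$, and leaves their other coordinates unchanged. Start at $(\theta,\xi,\gamma,\beta)\in\dSS(\cF)$ and lower all positive coordinates of $m^\Sigma(\xi)$ towards zero. Since the microsupport is closed, it contains $(\theta,0,\gamma,\beta-m^\Sigma(\xi))$. But $\cF$ is non-characteristic, so $\beta=m^\Sigma(\xi)$.
\end{proof}

\end{document}
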